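\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{known}{Gaussian minorants}
\newcommand{\la}{\lessapprox}
\newcommand{\dv}{\operatorname{div}}
\begin{document}

\title{Defects Spread over the Whole Sphere in Thomson's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study where the defects lie in the ground states of $N$ Coulomb charges on a sphere. We prove that, for large $N$, every cap of angular radius $r\ge N^{-1/6}(\log N)^A$ contains at least $r^3\sqrt N/(\log N)^A$ charges with fewer than six neighbours, and at least that number with more than six. Here $A$ is an absolute constant. Thus the icosahedral lattices are not ground states, as P\'erez-Garrido, Dodgson and Moore found numerically. Moreover, the extra defects cannot stay on the edges of an icosahedron, on twelve scars, or on any network of bounded length. The proof shows that a ground state sustains almost no shear, because a pair of dislocations would otherwise lower its energy.
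\end{abstract}
\maketitle

\section{INTRODUCTION}

When the preferred local order of a system cannot be continued globally, its ground state is shaped by defects. Thomson's problem is a basic example. It asks for the $N$ points of the unit sphere that minimize $\sum_{i<j}|x_i-x_j|^{-1}$. Join the points by their Delaunay triangulation, breaking ties in any way, and let $q_i$ be six minus the number of neighbours of $x_i$. We call $x_i$ a \emph{defect} if $q_i\ne0$. Euler's formula gives $\sum q_i=12$, so topology requires only twelve fivefold disclinations.

Dodgson and Moore \cite{DM} argued from elasticity theory that dislocations, that is, fivefold--sevenfold pairs, should appear in large systems. P\'erez-Garrido, Dodgson and Moore \cite{PDM} confirmed this numerically for a few thousand charges. They expected the dislocations to settle along the lines joining the disclinations as $N$ grows. Later theory and experiment led to the picture of twelve finite grain boundaries, or scars \cite{BNT,Bausch}. Numerical searches find no icosahedral lattice to be optimal beyond $N=632$ \cite{AP}. Recent searches \cite{AW,Shao} give elaborate patterns, some with isolated dislocations besides the scars.

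Rigorous work has dealt with the separation and equidistribution of the charges \cite{Dahlberg,KM} and, very recently, with the plane. There the triangular lattice has been proved universally optimal \cite{OAI}. Muratov and Simon \cite{MS} have announced rigidity estimates for Coulomb charges on flat tori, with examples in which defects are unavoidable. We know of no earlier theorem that locates defects on the sphere.

We prove that they occur everywhere. The relevant scale is suggested by continuum theory \cite{AG}. Measure lengths in lattice spacings, and let the sphere have radius $R$. A patch of size $\ell$ without dislocations carries a strain of order $\ell^2/R^2$. Slip across the patch then releases an energy of order $\ell^3/R^2$ \cite{PK}, while the two dislocations that bound the slip cost about $\log\ell$. Slip should therefore pay beyond $\ell\approx R^{2/3}$, an angle of order $N^{-1/6}$. We make this argument rigorous for the exact Coulomb energy, with no assumption of symmetry, elasticity or crystalline order.

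\section{ANALYTICAL METHOD}

We rescale to the sphere $S$ of radius $R=(N/4\pi)^{1/2}$ and take $N$ large. Let $X=\{x_i\}$ be a ground state, $\mu=\sum\delta_{x_i}$, $\sigma$ the area measure, and $\nu=\mu-\sigma$. Let $\Lambda$ be the planar triangular lattice of density one. Its spacing is $a=(2/\sqrt3)^{1/2}$, and $ae_1\in\Lambda$.

We write $f\lesssim g$ for $f\le Cg$. We write $f\la g$, or $f=O^*(g)$, for $|f|\le C(\log R)^Cg$. The constants are absolute unless indicated. Also $\langle z\rangle=1+|z|$, and $B_s$ is the disc of radius $s$ about $0$. A \emph{bump of scale} $\rho\ge1$ is a smooth function supported in a ball of radius $C\rho$, with $|\nabla^j\psi|\le C_j\rho^{-j}$. We fix a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Two outside results are used. One is the rigidity theorem of Friesecke, James and M\"uller \cite{FJM}: for an $H^1$ map $Y$ of a disc into the plane there is a rotation $\Theta$ with $\int|\nabla Y-\Theta|^2\lesssim\int\operatorname{dist}^2(\nabla Y,SO(2))$. The other is Theorem 1.2 of Ref.~\cite{OAI}, whose proof is computer-assisted and is accompanied by a Lean formalization. Put $g_\alpha(x)=e^{-\pi\alpha|x|^2}$.

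\begin{known}
For every $\alpha>0$ there is a real radial Schwartz function $f_\alpha$ on $\mathbb R^2$ with $f_\alpha\le g_\alpha$ and $\hat f_\alpha\ge0$, such that $f_\alpha=g_\alpha$ on $\Lambda\setminus\{0\}$ and $\hat f_\alpha=0$ at the nonzero points of the dual lattice.
\end{known}

\subsection*{Smoothing the interaction}

Let $\varrho$ be a smooth radial probability density on $\mathbb R^3$, supported in $|x|\le1/50$, and put $K=\varrho*|x|^{-1}$. This kernel is smooth, superharmonic and radially nonincreasing. It is at most $1/|x|$, with equality for $|x|\ge1/50$. The first lemma uses classical potential theory \cite{Dahlberg,KM} and a separation argument due to Lieb (see \cite{RS}).

\begin{lemma}\label{pot}
The charges of $X$ are at least $1/14$ apart, and $X$ minimizes $\sum_{i<j}K(x_i-x_j)$ among all $N$-tuples in $S$. For every bump $\psi$ of scale $\rho$ in $\mathbb R^3$, $|\int\psi\,d\nu|\lesssim\rho$.
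\end{lemma}

\begin{proof}
Take any minimizer for $K$. The potential of $\sigma$ is $\Phi=N/\max(R,|x|)$, which has Lipschitz constant $4\pi$. Put $h_i=\sum_{j\ne i}K(\cdot-x_j)-\Phi$. Its minimum $m_i$ on $S$ is attained at $x_i$, and is negative because the mean is negative. Off $S$ the function $h_i$ is superharmonic, and it vanishes at infinity, so $h_i\ge m_i$ everywhere. Averaging over the unit sphere about $x_i$ gives
\[
m_i\le m_i+1-K(x_i-x_j)+4\pi\qquad(j\ne i).
\]
Hence $|x_i-x_j|>1/14$. The two energies therefore have the same minimum and the same minimizers.

Let $h=K*\mu-\Phi$. Within distance $1/20$ of $x_i$, the function $h_i+\Phi-m_i-N/R+1$ is harmonic and positive, and it equals $1$ at $x_i$. By Harnack's inequality, $h\le C$ within $1/50$ of each charge. Elsewhere $h$ is subharmonic, so $h\le C$ everywhere.

If $E$ is the energy of $X$, then $\sum m_i=2E-N^2/R$. This is at least $-CN$, because $\varrho*\mu-\sigma$ has positive Coulomb energy. So $h\ge\max m_i\ge-C$. Finally
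\[
\int\psi\,d(\varrho*\mu-\sigma)=-\frac1{4\pi}\int h\,\Delta\psi=O(\rho),
\]
and removing $\varrho$ changes the left side by $O(\rho)$.
\end{proof}

It follows that every cap of some fixed radius contains a charge. The Delaunay triangles thus have bounded sides and angles bounded below, and the $q_i$ are bounded.

\subsection*{Charts and labels}

A point $p\in S$ and an oriented orthonormal frame at $p$ determine the equal-area chart
\[
P(x)=\bigl(x\sqrt{1-|x|^2/4R^2},\ R-|x|^2/2R\bigr).
\]
We use it on discs $B_{Cs}$ with $s\lesssim R^{2/3}$, so that $s^2/R^2\lesssim1/s$. There
\begin{equation}\label{chart}
|P(x)-P(y)|^2=(x-y)\cdot\mathsf A(x,y)(x-y),\qquad |\nabla^j(\mathsf A-I)|\lesssim s^{2-j}R^{-2}\lesssim s^{-1-j}.
\end{equation}
In a chart we draw the Delaunay edges straight, and write $\delta_e=|e|-a$.

Suppose that all vertices of a planar triangulation in a disc of radius $\rho$ have degree six. Suppose also that the affine maps of its triangles onto an equilateral triangle of side $a$ are $C_1$-bi-Lipschitz. Unrolling the triangles onto those of $\Lambda$ gives an orientation-preserving local homeomorphism, unique up to a symmetry of $\Lambda$. It is $C_1$-Lipschitz, since the disc is convex. Lifting radial segments gives an inverse $Y$ on a disc of radius $c\rho$. This inverse is $C_1$-bi-Lipschitz, and its image contains a disc of radius $c'\rho$ about the original centre. We call $Y$ a \emph{labelling}. It maps the points of $\Lambda$ onto the vertices in its image.

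\subsection*{Energy and strain}

Let $Z$ be a periodic planar set of density one, with $n$ points per period. Sums over $x$ run over one period. The Ewald energy of $Z$ is
\begin{align}
W(Z)&=\frac12\lim_{\rho\to\infty}\Bigl[\sum_x\sum_{y\in Z\setminus x}\frac{\chi(|x-y|/\rho)}{|x-y|}-n\int\frac{\chi(|z|/\rho)}{|z|}\,dz\Bigr]\label{ewald}\\
&=\frac12\int_0^\infty\Bigl[\sum_x\sum_{y\in Z\setminus x}g_\alpha(x-y)-\frac n\alpha\Bigr]\frac{d\alpha}{\sqrt\alpha}.\nonumber
\end{align}
Any smooth compactly supported cutoff equal to $1$ near $0$ gives the same limit. For the lattice, $W=n\zeta_\Lambda/2$, where the Epstein zeta value is
\begin{equation}\label{zeta}
\zeta_\Lambda=6a^{-1}\zeta(\tfrac12)\,\bigl(1-2^{-1/2}+4^{-1/2}-5^{-1/2}+\cdots\bigr)<0 .
\end{equation}

Call $x\in Z$ \emph{hexagonal} if exactly six other points lie within $3a/2$ of it, and these lie within a small fixed distance of the six vertices of a regular hexagon of side $a$ centred at $x$. They are then its Delaunay neighbours. Let $B$ be the number of points per period that are not hexagonal. Let $\Xi=B+\sum(|x-y|-a)^2$, the sum being over hexagonal $x$ and their neighbours $y$.

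The next lemma is of the kind announced in Ref.~\cite{MS}. We derive it from the Gaussian minorants, using the Gaussian decomposition of Ref.~\cite{PS} and a resummation in the manner of Theil \cite{Theil}.

\begin{lemma}\label{plane}
If the points of $Z$ are at least $1/15$ apart, then $\Xi\lesssim W(Z)-n\zeta_\Lambda/2$.
\end{lemma}

\begin{proof}
Define
\[
d_\alpha(x)=\sum_{y\in Z\setminus x}g_\alpha(x-y)-\sum_{m\in\Lambda\setminus0}g_\alpha(m),\qquad D_\alpha=\sum_xd_\alpha(x).
\]
Put $F=\sum_{y\in Z}f_\alpha(\cdot-y)-\hat f_\alpha(0)$. Poisson summation on $\Lambda$ gives
\[
d_\alpha(x)=F(x)+\sum_{y\ne x}(g_\alpha-f_\alpha)(x-y).
\]
If $c_\xi$ are the Fourier coefficients of $\sum_{y\in Z}\delta_y$, then $\sum_xF(x)=n\sum_{\xi\ne0}\hat f_\alpha(\xi)|c_\xi|^2\ge0$. So $D_\alpha\ge0$. Since $\langle\xi\rangle^4\hat f_\alpha^2\le C_\alpha\hat f_\alpha$, Sobolev's inequality and the separation give $\sum_xF(x)^2\le C_\alpha D_\alpha$. Hence, for each $\theta>0$, at most $C_{\alpha,\theta}D_\alpha$ points have $|d_\alpha(x)|>\theta$.

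\emph{Counting.} Take $\alpha$ large. Put $\gamma=e^{-\pi\alpha a^2}$, and give a bond $xy$ the weight $v=g_\alpha(x-y)/\gamma$. Suppose that $|d_\alpha|\le\gamma/100$ and $|d_{2\alpha}|\le\gamma^2/100$ at all points within $2a$ of $x$. None of these points then has a neighbour closer than $a-C/\alpha$. So at most six other points lie within $a+c$ of $x$, for a small absolute $c$. More distant points contribute $o(1)$ to $\sum v$ and $\sum v^2$ as $\alpha\to\infty$. Giving missing neighbours the weight zero, we get
\[
\sum_{j=1}^6(v_j-1)^2=\sum v_j^2-2\sum v_j+6\le\tfrac3{100}+o(1).
\]
All six neighbours are therefore present, at distance $a+O(1/\alpha)$, and the bound on mutual distances makes $x$ hexagonal. Thus $B\le C_\alpha(D_\alpha+D_{2\alpha})$.

\emph{Bond lengths.} Let $S_1=\sum(v-1)$ and $S_2=\sum(v-1)^2$, over the bonds at hexagonal points. For these bonds, uniformly in $\alpha\ge1$,
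\[
|\delta_e|\lesssim|v-1|,\qquad \delta_e=-\frac{v-1}{2\pi\alpha a}+O\bigl((v-1)^2\bigr).
\]
Hence $|\sum\delta_e|+\sum\delta_e^2\lesssim|S_1|+S_2$.

Let $x$ be at a large distance $\rho$ from the points that are not hexagonal. There are six labellings with $Y(0)=x$, one for each directed bond at $x$. For $|m|\le c\rho$ they satisfy $|Y(m)-x|^2\ge0.8|m|^2$. The terms of $d_\alpha(x)$ and $d_{2\alpha}(x)$ not covered by these $m$ are $O(e^{-c\rho^2})$, and add up over $x$ to $O(B)$.

For each $m$ with $|m|>a$, fix a chain of $O(|m|)$ lattice triangles from $0$ to $m$. Then $|Y(m)-x|^2$ is a smooth function of the side lengths in the image of the chain, so
\[
|Y(m)-x|^2-|m|^2=\sum_{e\in\rm chain}c_{m,e}\,\delta_{Y(e)}+O\Bigl(|m|^C\sum_{e\in\rm chain}\delta_{Y(e)}^2\Bigr),\qquad |c_{m,e}|\lesssim|m|^C.
\]
For fixed $e$, the directed bond $Y(e)$ runs once through all directed bonds as the labelling varies, with $O(|m|^2B)$ exceptions. The linear terms therefore add up to $O(|m|^C)(|\sum\delta_e|+B)$. Now expand the Gaussians in the squared distance and use $|m|^2\ge3a^2$. This gives
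\begin{align*}
D_\alpha/\gamma&=S_1+O(e^{-c\alpha})(|S_1|+S_2)+O_\alpha(B),\\
D_{2\alpha}/\gamma^2&=2S_1+S_2+O(e^{-c\alpha})(|S_1|+S_2)+O_\alpha(B).
\end{align*}
Hence $D_\alpha+D_{2\alpha}\ge c_\alpha\Xi$ with $c_\alpha>0$, for all large $\alpha$. The best $c_\alpha$ is an infimum of continuous functions of $\alpha$, so it is measurable. Integrate, using $W(Z)-n\zeta_\Lambda/2=\frac12\int D_\alpha\alpha^{-1/2}d\alpha$.
\end{proof}

\begin{lemma}\label{local}
In any chart, for $1\le s\lesssim R^{2/3}$, the Delaunay edges of $X$ in $B_s$ satisfy $\sum\delta_e^2\la s$.
\end{lemma}

\begin{proof}
We may assume that $s$ exceeds a large power of $\log R$. Put $J(\nu)=\frac12\iint K\,d\nu\,d\nu$. Suppose that a configuration has fewer than $N$ charges. Its potential, including the background, has negative mean on $S$, so a charge can be added at a cost of at most $K(0)/2$. Hence every $X'$ with at most $N$ points satisfies
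\begin{equation}\label{compare}
J(\nu)\le J(\mu_{X'}-\sigma)+C(N-|X'|).
\end{equation}

Call a signed measure \emph{balanced} if its total variation in unit balls is bounded and it gives $O^*(\rho)$ on every bump of scale $\rho$. Both $\nu$ and $\nu_\Lambda=\sum_{m\in\Lambda}\delta_m-dx$ are balanced. Split $K=\sum K_\rho$ dyadically, with $\rho K_\rho$ a bump of scale $\rho$ supported in $|z|\le2\rho$. Let $Q$ be a rectangle with sides of order $s$. We need three facts.

(a) The restriction of a balanced measure to $Q$ is balanced. To see this, use a Whitney partition of unity in $Q$, stopped at scale one. A bump of scale $\rho$ meets $O(\rho/t)$ boxes of size $t\le\rho$, each giving $O^*(t)$, and $O(1)$ larger boxes. Likewise the periodic extension of a neutral balanced measure on $Q$ is balanced. At a scale $\rho>s$, each of the $O(\rho^2/s^2)$ cells gives $O^*(s^2/\rho)$.

(b) If $\nu_1$ and $\nu_2$ are balanced and carried by $Q$ and its complement, their interaction is $O^*(s)$. Indeed $K_\rho*\nu_2$ has derivatives $O^*(\rho^{-j})$, and in $Q$ it vanishes outside a boundary layer of width $O(\rho)$. This layer is covered by $O(1+s/\rho)$ bumps of scale $\min(\rho,s)$, so each $\rho$ contributes $O^*(s)$. On $S$ there are $O(\log R)$ scales. In the plane we use this only for neutral $\nu_1$, which gives a further factor $s/\rho$ when $\rho>s$.

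(c) For a balanced measure on $Q$, replacing chordal by planar distances changes $J$ by $O^*(s)$. By (\ref{chart}), each scale $\rho\lesssim s$ contributes $O^*((s/\rho)^2\rho/s)$.

Now take for $Q$ a period rectangle of $\Lambda$ containing $B_{2s}$. Obtain $Q'$ by removing a border whose width is a sufficiently large power of $\log R$. By (a), the numbers of charges in $Q$ and $Q'$ equal their areas up to $O^*(s)$, with an error bound independent of the border. We can therefore complete $X\cap Q'$, by points of a fine grid in the border, to a set $Z$ of exactly $|Q|$ points whose periodic extension is $1/15$-separated. Put $\nu_Z=\mu_Z-1_Qdx$.

Let $X'$ consist of $X$ outside $Q$ and of $\Lambda\cap Q'$. Then $0\le N-|X'|\la s$. Changes of bounded density within the border preserve balance. They alter $J$ by $O^*(s)$, because their total variation is $O^*(s)$ and balanced measures on $S$ have potential $O^*(1)$. So (\ref{compare}) and (b) give
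\[
J(\nu_Z)\le J(\nu_\Lambda|_Q)+O^*(s).
\]
By (c), this also holds in the plane. By (b), we may add to each side half its interaction with its periodic copies. The two sides then become the Ewald energies, up to the same constant multiple of $|Q|$. Lemma \ref{plane} gives $\Xi\la s$. Hexagonal charges in $B_s$ have the same six neighbours on the sphere, and all other edges have bounded length.
\end{proof}

\subsection*{Slip}

Lemma \ref{local} allows a strain of order $s^{-1/2}$ in a disc of radius $s$. The main step improves this, on average, to $1/s$ when the disc has no defect. Below, bumps of scale $s$ are supported in $B_{Cs}$. The constant $C$ grows finitely many times, and $M$ is chosen much larger than its last value.

\begin{lemma}\label{slip}
There are constants $M$ and $s_0$ with the following property. Suppose that $s_0\le s\le R^{2/3}$ and that the cap of radius $Ms$ about $p$ has no defect. Then the frame at $p$ can be chosen so that a labelling $Y$, with $Y(0)=O(1)$, satisfies
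\begin{equation}\label{rigid}
\Bigl|\sum_{m\in\Lambda}Y(m)\otimes\nabla\varphi(m)+I\int\varphi\Bigr|\la s
\end{equation}
for every bump $\varphi$ of scale $s$.
\end{lemma}

\begin{proof}
\emph{Step 1. The displacement.} By Lemma \ref{local} and Ref.~\cite{FJM}, we can turn the frame so that $u=Y-{\rm id}$ satisfies
\begin{equation}\label{u}
\int|\nabla u|^2\la s,\qquad \sup|u|\la\sqrt s .
\end{equation}
For the second bound, compare the means of $u$ on concentric dyadic discs and use that $u$ is Lipschitz.

Let $T=\sum_m u(m)\delta_m$. Then $\langle\nabla T,\varphi\rangle=O^*(s^{3/2})$. By Lemma \ref{pot}, $\sum\varphi(Y(m))=\int\varphi+O(s)$, and the same holds for $\sum\varphi(m)$. Taylor's formula and (\ref{u}) give
\begin{equation}\label{div}
\langle\dv T,\varphi\rangle=O^*(s).
\end{equation}

Fix a bump $\varphi\ge0$ and put $U(x)=s^{-2}\langle T,\varphi(\cdot-x)\rangle$. On $B_{20s}$,
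\begin{equation}\label{U}
|\nabla^jU|\la s^{1/2-j},\qquad|\dv U|\la1/s .
\end{equation}
Let $1\le\lambda\le s$ and $\mathcal I=[0,\lambda]\times\{0\}$. Steps 2--5 will prove that
\begin{equation}\label{shear}
\int_{\mathcal I}(\partial_1U_2+\partial_2U_1)=O^*(1).
\end{equation}

\emph{Step 2. A dislocation dipole.} Define
\[
\psi(x)=x_2\,\chi(2x_2/x_1)\,\chi\bigl(2x_2/(\lambda-x_1)\bigr)\qquad(0<x_1<\lambda,\ x_2\ge0),
\]
and $\psi=0$ elsewhere. Let $w=\pm a(\partial_2\psi,-\partial_1\psi)$, taking the upper value on $\mathcal I$, and let $b=\pm ae_1$. The field $w$ is bounded, is supported in $B_s$, and is divergence-free as a distribution.

Let $r(x)$ be one plus the distance from $x$ to the nearer end of $\mathcal I$. If $r(x)$ is large, then on the disc of radius $cr(x)$ about $x$ one of the following holds:

(i) $w$ is smooth, with $|\nabla^jw|\lesssim r(x)^{-j}$;

(ii) the disc meets $\mathcal I$, and $w=b\,1_{\{x_2\ge0\}}$ on it.

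For $n,m\in\Lambda$ write $z=n-m$ and $Dw=w(n)-w(m)$. The differences of $w$ over nearest neighbours add up to $O(s)$. Hence $\sum_m|Dw|^2\lesssim s|z|$ for each $z$, and
\begin{equation}\label{Dw}
\sum_{|z|\lesssim s}\sum_m|Dw|^2\langle z\rangle^{-3}\lesssim s\log s .
\end{equation}

\emph{Step 3. Reduction to sums over the perfect lattice.} For $t\in\Lambda\cap\operatorname{supp}\varphi$, move each charge $Y(n+t)$ to $Y(n+t)+w(n)$. Call the resulting measure $\mu'$. By Lemma \ref{pot}, the $K$-energy does not decrease, and its first variation vanishes. So its Taylor remainder after first order is nonnegative. Split $K=k+k_\infty$, with $k(z)=K(z)\chi(|z|/s)$.

The remainder for $k_\infty$ has two parts. One is the sum, over the $O(s^2)$ moved charges, of the Taylor remainders of $k_\infty*\mu$. On $S$ this potential is a constant plus $k_\infty*\nu$. By Lemma \ref{pot} its second derivatives are $O(s^{-2})$, so this part is $O(1)$.

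The other part is $\frac12\iint k_\infty\,d(\mu'-\mu)\,d(\mu'-\mu)$. If $|\nabla^jF|\lesssim s^{-j}$ for $j=1,2$, then (\ref{u}) gives
\[
\int F\,d(\mu'-\mu)=\sum_n\nabla F(n+t)\cdot w(n)+O^*(\sqrt s)=O^*(\sqrt s).
\]
Here the sum differs by $O(1)$ from the corresponding integral, which is zero. Applying this in both variables to $sk_\infty$ shows that the second part is $O^*(1)$.

The remainder for $k$ involves only labelled charges. By (\ref{chart}), passing from chordal to planar distances changes the remainder for a pair by $O(s^{-1}\langle z\rangle^{-3}|Dw|^2+s^{-3}\langle z\rangle^{-1})$. By (\ref{Dw}), the total change is $O(\log s)$. Put
\[
G(z,d)=k(z+d)-k(z)-\nabla k(z)\cdot d,\qquad D_tu=u(n+t)-u(m+t).
\]
We have shown that $\frac12\sum_{n,m}G(z+D_tu,Dw)\ge-O^*(1)$.

For bounded $d$ we have $|\nabla_z^jG|\lesssim|d|^2\langle z\rangle^{-3-j}$. Since $Y$ is bi-Lipschitz, $|z+D_tu|$ is comparable to $|z|$. Linearizing in $D_tu$ therefore costs $O(|Dw|^2|D_tu|^2\langle z\rangle^{-5})$ per pair. This follows from Taylor's formula if $|D_tu|\le|z|/2$, and by bounding each term separately otherwise.

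Now sum over $t$ with weights $\varphi(t)/s^2$. By (\ref{u}), the weighted sum of $|D_tu|^2$ is $O^*(|z|^2/s)$, so by (\ref{Dw}) the total error is $O^*(1)$. Thus
\begin{equation}\label{basic}
c_\varphi H+L\ge-O^*(1),\qquad H=\tfrac12\sum_{n,m}G(z,Dw),\quad L=\tfrac12\sum_{n,m}\nabla_zG(z,Dw)\cdot DU,
\end{equation}
where $c_\varphi=s^{-2}\sum\varphi(t)=O(1)$.

Let $\kappa$ be a radial Schwartz function whose Fourier transform is $1$ on $B_{1/16}$ and vanishes outside $B_{1/8}$. Cut $U$ off smoothly outside $B_{10s}$, which leaves $L$ unchanged, and then replace it by $\kappa*U$. On $B_{8s}$ this changes $\nabla U$ by $O^*(s^{-3/2})$. So it changes $L$ and (\ref{shear}) by $O^*(s^{-1/2})$. The first bound in (\ref{U}) now holds everywhere, and the second holds on $B_{8s}$.

Split $k=k_1+k_2$ with $k_2=\kappa*k$. Then $|\nabla^jk_2|\lesssim\langle z\rangle^{-1-j}$, and $k_2$ decays rapidly beyond $|z|=3s$. All higher moments of $\kappa$ vanish, so $k_1$ is a Schwartz function uniformly in $s$. Split $G$, $H$ and $L$ accordingly.

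\emph{Step 4. The long waves.} Put
\[
\beta=\sum_n(\delta_{n+w(n)}-\delta_n),\qquad\beta_0=-\dv\sum_nw(n)\delta_n .
\]
Let $\kappa'$ be a radial Schwartz function whose Fourier transform is $1$ near $B_{1/4}$ and is supported in $B_{1/2}$. We claim that
\[
|\kappa'*\beta|(x)+|\kappa'*\beta_0|(x)\lesssim r(x)^{-2}.
\]
Lattice points farther than $cr(x)$ from $x$ contribute less than any power of $1/r(x)$. In case (ii), replace $w$ by $b\,1_{\{x_2\ge0\}}$ everywhere. Then $\beta$ vanishes, and each row of $\kappa'*\beta_0$ sums to zero by Poisson's formula. In case (i), replace $w$ by its affine approximation at $x$, at a cost $O(r^{-2})$. Poisson's formula then gives $\det(I+\nabla w)^{-1}-1=O(r^{-2})$ and $-\dv w=0$ respectively. This proves the claim.

Both convolutions are also $O(|x|^{-10})$ outside $B_{2s}$. Hence, for bounded $F$ with spectrum in $B_{1/4}$,
\begin{equation}\label{beta}
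|\langle\beta,F\rangle|+|\langle\beta_0,F\rangle|\lesssim\log s\,\sup_{B_{2s}}|F|+s^{-8}\sup|F| .
\end{equation}

The function $\sum_mk_2(\cdot-m)$ is constant. Therefore $H_2=\frac12\iint k_2\,d\beta\,d\beta=O(\log^2s)$. With $V=k_2*\beta$ and $V_0=k_2*\beta_0$, it also follows that
\begin{align*}
L_2&=\sum_nU(n)\cdot\bigl[\nabla V(n+w(n))-\nabla V_0(n)\bigr]\\
&=\sum_nU(n)\cdot\nabla(V-V_0)(n)+\int U\cdot\nabla V\,d\beta-\sum_n\bigl[U(n+w(n))-U(n)\bigr]\cdot\nabla V(n+w(n)).
\end{align*}
The first sum equals the corresponding integral, namely $-\langle\beta-\beta_0,k_2*\dv U\rangle$. Since $\int|k_2|\lesssim s$, it is $O^*(1)$ by (\ref{U}) and (\ref{beta}). The second term equals
\[
\tfrac12\iint(U(x)-U(y))\cdot\nabla k_2(x-y)\,d\beta(x)\,d\beta(y).
\]
Its kernel is $O(\sup|\nabla U|)$, so (\ref{beta}) in each variable bounds it by $O^*(s^{-1/2})$. The third term is $O(\sup|\nabla U|\log^2s)$, because $\|\kappa'*\beta\|_{L^1}\lesssim\log s$ and $|\nabla k_2|\lesssim\langle z\rangle^{-2}$. Thus $H_2$ and $L_2$ are $O^*(1)$.

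\emph{Step 5. The short range.} Pairs with $|z|\ge cr(m)$, or with $r(m)$ bounded, contribute $O(1)$ to $H_1$. The other pairs in case (i) contribute $O(\sum_{m\in B_{2s}}r(m)^{-2})=O(\log s)$. In case (ii) only pairs that cross $\mathcal I$ contribute. The same bounds hold for $L_1$, with a factor $\sup|\nabla U|$.

Up to such errors, then, we may sum over $m$ with $0<m_1<\lambda$ and $m_2<0$, and over $z$ with $m_2+z_2\ge0$. In this sum $Dw=b$, and the factor $\frac12$ is dropped.

Translation by $b$ and the reflection $z_1\mapsto-z_1$ preserve each row of $\Lambda$. So $G_1(z,b)$ sums to zero on each row, and $H_1=O(\log s)$.

In $L_1$, replace $DU$ by $\nabla U(m_1,0)z$ and the sum over $m$ by an integral. The error is $O^*(s^{-1/2})$. With $\mathsf F=\int_{\mathcal I}\nabla U$, we obtain
\[
\sum_{z_2>0}z_2\,\nabla_zG_1(z,b)\cdot\mathsf Fz=-\frac12\sum_{z\in\Lambda}z_2\bigl[\nabla k_1(z)\cdot\mathsf Fb+b\cdot\nabla^2k_1(z)\mathsf Fz\bigr].
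\]
Here we shifted $z$ by $b$ in one term and used evenness in $z$. By sixfold symmetry, each shell of $\Lambda$ averages polynomials of degree at most four as a circle does. Hence
\[
L_1=\mp a\,\mathcal G\,(\mathsf F_{12}+\mathsf F_{21})+O^*(1),\qquad \mathcal G=\frac1{16}\sum_{z\in\Lambda}\mathcal Dk_1(z),\qquad\mathcal D=\rho^2\partial_\rho^2+3\rho\,\partial_\rho,
\]
where $\rho=|z|$.

Since $\rho\,\mathcal Df=(\rho^3f')'$, the functions $\mathcal Dk_2$ and $\mathcal D(\chi(\rho/s)/\rho)$ have integral zero. The first has spectrum in $B_{1/8}$, so its lattice sum vanishes, and we may replace $k_1$ by $k$ in $\mathcal G$. The second is $-1/\rho$ times a cutoff at scale $s$. By (\ref{ewald}) and (\ref{zeta}),
\[
\mathcal G\to-\zeta_\Lambda/16>0\qquad(s\to\infty).
\]
This limit is the familiar shear modulus of the Wigner crystal \cite{BM}. Using both signs of $b$ in (\ref{basic}) proves (\ref{shear}).

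\emph{Step 6. From segments to bumps.} Let $\Sigma=\partial_1T_2+\partial_2T_1$, and let $A_\lambda\varphi$ be the mean of $\varphi(\cdot-\tau e_1)$ over $0\le\tau\le\lambda$. Equation (\ref{shear}) says that $\langle\Sigma,A_\lambda\varphi\rangle=O^*(s^2/\lambda)$. This holds for all bumps, since each is a difference of nonnegative ones. Now
\[
A_\lambda\varphi-A_{2\lambda}\varphi=\tfrac12A_\lambda[\varphi-\varphi(\cdot-\lambda e_1)],
\]
and the bracket is $\lambda/s$ times a bump. Also $\varphi-A_1\varphi$ is $1/s$ times a bump. Summing over dyadic $\lambda\le s$ gives $\langle\Sigma,\varphi\rangle=O^*(s)$.

Repeat the argument with the axes turned by $\pi/3$, and use (\ref{div}). The whole symmetric part of $\nabla T$ then gives $O^*(s)$ on bumps.

The derivatives of $\omega=\partial_1T_2-\partial_2T_1$ are linear combinations of derivatives of that symmetric part. A bump of integral zero is $s$ times the divergence of a pair of bumps. So $\omega$ gives $O^*(s)$ on bumps of integral zero. Consequently there is a number $\theta=O^*(s^{-1/2})$, independent of $\varphi$, with
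\[
\langle\nabla T,\varphi\rangle=\theta\begin{pmatrix}0&-1\\1&0\end{pmatrix}\int\varphi+O^*(s).
\]
Since $\theta^2\la1/s$ and $\sum m\otimes\nabla\varphi(m)=-I\int\varphi+O(s)$, turning the frame by $\theta$ gives (\ref{rigid}).
\end{proof}

\section{RESULTS}

\begin{theorem}
There are absolute constants $A$ and $N_0$ such that the following holds for $N\ge N_0$. Put $r_N=N^{-1/6}(\log N)^A$. In every ground state of Thomson's problem, every spherical cap of angular radius $r\in[r_N,\pi]$ contains at least
\[
\frac{r^3\sqrt N}{(\log N)^A}
\]
charges with fewer than six neighbours, and at least that number with more than six.
\end{theorem}

\begin{proof}
We may assume $r\le1/2$. Work on $S$, where the cap has radius $\ell=rR$. Let $\mathcal N$ be the number of defects in the concentric cap of radius $\ell/2$.

\emph{Neighbouring frames.} Let $d(p)$ be the distance from $p$ to the nearest defect, and put
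\[
s(p)=\min\{R^{2/3},\max(1,d(p)/M)\}.
\]
This function is $1/M$-Lipschitz. At each $p$ choose the frame given by Lemma \ref{slip} at scale $s(p)$, or any frame if $s(p)<s_0$.

Let $p$ and $p'$ be joined by a path of length at most $s=s(p)$. We claim that parallel transport along the path takes the frame at $p$ to the frame at $p'$, up to a multiple of $\pi/3$ and an angle $O^*(1/s)$. For bounded $s$ there is nothing to prove.

Otherwise, let $\Theta$ be the matrix of the transport in the two frames. The Christoffel symbols of both charts are $O(s/R^2)$ on $B_{Cs}$. The change of chart is therefore
\[
x\mapsto\Theta x+x_0+O(s^3/R^2),\qquad |x_0|\lesssim s,
\]
and the error is $O(1)$. The two labellings differ by an orientation-preserving symmetry $\Gamma$ of $\Lambda$, with linear part $\Gamma_0$. Thus
\[
Y'(\Gamma m)=\Theta Y(m)+x_0+O(1)\qquad(m\in\Lambda\cap B_s).
\]
Take a bump $\varphi$ in $B_s$ with $\int\varphi=s^2$. Apply (\ref{rigid}) to $\varphi$ at $p$, and to $\varphi\circ\Gamma^{-1}$ at $p'$. Since $\sum\nabla\varphi(m)=O(1)$ and $\sum|\nabla\varphi(m)|=O(s)$, we get $\Theta\Gamma_0^{T}=I+O^*(1/s)$. This is the claim.

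\emph{Holonomy.} Go around a circle of radius $t\in[\ell/8,\ell/4]$, concentric with the cap, in steps of length $s(p)$. Parallel transport turns a frame by the enclosed area divided by $R^2$. This angle is at least $c\ell^2/R^2$ and is less than $\pi/6$. By the claim it is also a multiple of $\pi/3$, up to the sum of the errors. Hence
\[
\frac{\ell^2}{R^2}\la\oint\frac{dl}{s(p)^2}.
\]
Integrate over $t$. Defects outside the cap of radius $\ell/2$ do not affect $s(p)$ on these circles. Each defect inside it contributes $O(\log R)$ to $\int s(p)^{-2}d\sigma$. Therefore
\begin{equation}\label{count}
\ell^3/R^2\la\mathcal N+\ell^2R^{-4/3}.
\end{equation}
Since $\ell/R^{2/3}\gtrsim(\log N)^A$, the last term can be absorbed when $A$ is large. So $\ell^3/R^2\la\mathcal N$, with constants independent of $A$.

\emph{Signs.} Let $\varphi$ be a bump of scale $s=R^{2/3}$ in a chart, and write $\varphi_i=\varphi(x_i)$. The number $\pi q_i/3$ is the sum, over the triangles at $x_i$, of the angle at $x_i$ minus $\pi/3$.

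Let the sides opposite the vertices $1,2,3$ of a triangle have lengths $a+\delta_1$, $a+\delta_2$, $a+\delta_3$. The angle at vertex $1$ is then
\[
\frac\pi3+\frac{2\delta_1-\delta_2-\delta_3}{\sqrt3\,a}+O\Bigl(\sum\delta_j^2\Bigr),
\]
and the three remainders in a triangle add up to zero. For an edge $e=ij$, let $k$ and $l$ be the two opposite vertices. Collecting terms gives
\[
\frac\pi3\sum q_i\varphi_i=\frac2{\sqrt3\,a}\sum_e\delta_e(\varphi_k+\varphi_l-\varphi_i-\varphi_j)+O\Bigl(s^{-1}\sum\delta_e^2\Bigr).
\]
The vector $x_k+x_l-x_i-x_j$ is bounded by a constant times the largest deviation of the five edges involved. By Lemma \ref{local},
\[
\Bigl|\sum q_i\varphi_i\Bigr|\lesssim s^{-2}\sum|\delta_e|+s^{-1}\sum\delta_e^2\la1 .
\]

Now choose a smooth $0\le\Psi\le1$, supported in the cap and equal to $1$ on the cap of radius $\ell/2$, which is a sum of $O(\ell^2R^{-4/3})$ such bumps. Then
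\[
\sum|q_i|\Psi(x_i)\ge\mathcal N,\qquad\Bigl|\sum q_i\Psi(x_i)\Bigr|\la\ell^2R^{-4/3}.
\]
For large $A$ the second quantity is at most $\mathcal N/2$. The $q_i$ are bounded, so the cap contains at least $c\mathcal N$ defects of each sign. Finally $\ell^3/R^2=r^3\sqrt{N/4\pi}$, and we enlarge $A$ to absorb the constants.
\end{proof}

\begin{corollary}
For large $N$, no configuration whose only defects are twelve disclinations is a ground state. Suppose that all defects of a ground state lie within distance $r_N$ of $j$ curves of total length $\mathcal L$ on the unit sphere. Then
\[
\mathcal L+jr_N\gtrsim N^{1/6}(\log N)^{-A}.
\]
\end{corollary}

\begin{proof}
The first statement is immediate. For the second, every point of the sphere lies within $r_N$ of a defect, and so within $2r_N$ of the curves. That neighbourhood has area $O(\mathcal Lr_N+jr_N^2)$.
\end{proof}

\section{CONCLUSIONS}

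The instability of the icosahedral lattices seen in Ref.~\cite{PDM} holds for all large $N$, and it is local. Every patch larger than about $R^{2/3}$ lattice spacings contains defects of both signs. Up to logarithms, their number is at least the value $\ell^3/R^2$ that elasticity theory requires to screen the curvature. Thirty lines of dislocations, or twelve scars, can therefore describe ground states only over a bounded range of $N$. Any network that carries the defects must become dense, and its length must diverge.

We have not computed $A$ or $N_0$, and the theorem does not conflict with the patterns seen at accessible sizes. The elastic estimate suggests that the exponent $1/6$ is optimal, but we have not proved that caps of nearly that size without defects exist. It also remains open whether a ground state, with all its defects, can have the full icosahedral point group for arbitrarily large $N$.

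\end{document}
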